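\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\def\op{\oplus} \def\ot{\otimes} \def\k{\Bbbk}
\def\Hom{\operatorname{Hom}} \def\RHom{\operatorname{RHom}}
\def\Ext{\operatorname{Ext}} \def\Tor{\operatorname{Tor}}
\def\gr{\operatorname{gr}} \def\rk{\operatorname{rk}}
\def\id{\mathrm{id}} \def\p{\mathfrak{p}}

\begin{document}
\title[Zero divisors and Calabi-Yau deformations]{\bf Zero divisors and Calabi-Yau deformations of Artin-Schelter Gorenstein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Noetherian Artin-Schelter regular algebra is a domain. It follows that a PBW-deformation of such an algebra is Calabi-Yau only if its filtered Nakayama automorphism is the identity. In every global dimension $d\ge3$, and without a Koszul hypothesis, we show that the latter condition holds exactly when the deformation is defined by a potential. In dimension 3 we also treat non-Noetherian algebras: every Calabi-Yau PBW-deformation of a connected graded Calabi-Yau algebra generated in degree one is defined by a potential. He, Van Oystaeyen and Zhang had proved this for augmented deformations and for deformations of domains. We give an example which is of neither kind.
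\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a connected graded Artin-Schelter (AS) Gorenstein algebra of finite global dimension, and let $U$ be a Poincar\'e-Birkhoff-Witt (PBW) deformation of $A$. Then $U$ has a distinguished filtration-preserving Nakayama automorphism $\xi$, and $U$ is Calabi-Yau precisely when $\xi$ is inner. Whether $\xi$ is the identity can be read off from the relations. Whether it is inner depends on the units of $U$, and hence on the zero divisors of $A$. This accounts for the extra hypotheses in the work of He, Van Oystaeyen and Zhang \cite{HVZ}. They proved that a Calabi-Yau deformation of an $N$-Koszul Calabi-Yau algebra of dimension 3 is defined by a potential, provided that $U$ is augmented or $A$ is a domain \cite[Theorem 4.11]{HVZ}. The same two hypotheses occur in their results on Koszul algebras of arbitrary dimension \cite[Theorems 2.5 and 2.7]{HVZ}.

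Our purpose is to remove both hypotheses from the theorem in dimension 3, and to extend it to all Noetherian AS-Gorenstein algebras of finite global dimension $d\ge3$. For the extension we prove that these algebras are always domains. AS-regular algebras have long been conjectured to be domains; see \cite{RR} for the history and \cite{Cr} for a recent statement. For Noetherian algebras this was known when the global and Gelfand-Kirillov dimensions are at most 4 \cite[Theorem 3.9]{ATV}, and under further assumptions such as the Auslander condition \cite{Le} or a polynomial identity \cite{StZ}. To our knowledge the general Noetherian case was open.

Several earlier results on deformations are close to ours. Berger and Taillefer \cite{BT} showed in dimension 3 that deformations defined by potentials are Calabi-Yau, and characterized them by a linear condition. A converse is stated in Schedler's lectures \cite[Theorem 5.5.1]{Sc}, with a reference to informal notes and to \cite{VdB2}. We know of no treatment of the point at issue here, namely that an isomorphism $\Ext^3_{U^e}(U,U\ot U)\cong U$ is not assumed to respect filtrations. Wu and Zhu \cite{WZ} gave a Calabi-Yau criterion when $A$ is Noetherian, Koszul and Calabi-Yau. Shen and Lu \cite{SL} computed $\xi$ for Noetherian $A$ by homogenization. Karmazyn \cite{Ka} described the deformations of $N$-Koszul Calabi-Yau algebras given by higher derivatives of an inhomogeneous superpotential. For $d>3$ our potentials are of a different kind, that of Ginzburg \cite{Gi} and Van den Bergh \cite{VdB2}; the latter proved that they exist for complete and for graded Calabi-Yau algebras.

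Section 1 fixes the notation and lists the results that we quote. In Section 2 we prove that a Noetherian AS-Gorenstein algebra of finite global dimension is a domain (Theorem \ref{domain}). The idea is to localize the dualizing complex of a prime factor ring and then to compute an Euler characteristic.

In Section 3 we compute $\xi$ without Koszul or Noetherian assumptions (Proposition \ref{nak}), and show that $\xi=\id$ if and only if $U$ is defined by a potential (Proposition \ref{pot}). The main result is Theorem \ref{main}. It says in particular that a deformation of a Noetherian algebra $A$ is Calabi-Yau if and only if it is defined by a potential. Here $A$ need not be $N$-Koszul or generated in degree one, and its Calabi-Yau property is a conclusion rather than a hypothesis.

Section 4 deals with dimension 3, where we prove \cite[Theorem 4.11]{HVZ} with no extra condition (Theorem \ref{three}). We end with a Koszul Calabi-Yau algebra which has zero divisors, and a family of its deformations which admit no augmentation.

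\section{Preliminaries}

We work over a field $\k$, which has characteristic zero except in Section 2, where it is arbitrary. Graded algebras are finitely generated and connected, and Noetherian means left and right Noetherian. For graded modules, $\Hom$ and $\Ext$ include maps of all degrees, $M(n)_i=M_{n+i}$, and $H_M(t)=\sum_i(\dim M_i)t^i$. The bimodule ${}_1B_\phi$ is the algebra $B$ with its right action twisted by an automorphism $\phi$.

A graded algebra $A$ of global dimension $d<\infty$ is {\it AS-Gorenstein} if $\Ext^i_A(\k,A)=0$ for $i\ne d$ and $\Ext_A^d(\k,A)\cong\k(\ell)$ for some $\ell$. As in \cite{HVZ}, no growth condition is imposed. The Noetherian algebras of this kind are the Noetherian AS-regular algebras. A {\it deformation} of $A$ is an algebra $U$ with an exhaustive filtration $\k=F_0U\subseteq F_1U\subseteq\cdots$ and an identification $\gr U=A$. An algebra $U$ is {\it Calabi-Yau} of dimension $d$ if it has a finite resolution by finitely generated projective bimodules, and $\Ext^i_{U^e}(U,U\ot U)$ is zero for $i\neq d$ and isomorphic to $U$ for $i=d$.

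\begin{lem}\label{known} Let $A$ be AS-Gorenstein of global dimension $d$.

{\rm(i)} The Yoneda algebra $\Ext_A^*(\k,\k)$ is a finite dimensional Frobenius algebra.

{\rm(ii)} $\Ext^i_{A^e}(A,A\ot A)$ is zero for $i\ne d$, and is ${}_1A_\zeta(\ell)$ for $i=d$, where $\zeta$ is a graded automorphism.

{\rm(iii)} If $A$ is Noetherian, then $H_A(t)$ converges for $0<t<1$.
\end{lem}

For these facts see \cite{LPWZ}, \cite[Lemma 1.2]{RRZ} and \cite{SZ} respectively. A unit of $A$ has a nonzero constant term, so a graded inner automorphism of $A$ is trivial. Hence $A$ is Calabi-Yau if and only if $\zeta=\id$.

\begin{lem}\label{dual} Let $A$ be Noetherian and AS-Gorenstein of global dimension $d$, and let $B\neq0$ be a graded factor algebra of $A$. There is a bounded complex $R$ of graded $B$-bimodules such that:

{\rm(i)} each $H^i(R)$ is finitely generated on both sides;

{\rm(ii)} $\Ext^i_B(R,R)=0$ for $i\ne0$;

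{\rm(iii)} $H^{i-d}(R)\cong\Ext^i_A(B,A)(-\ell)$ as graded left $B$-modules.

\noindent Here $\Ext$ is taken over left modules, and $B$ acts on $\Ext^i_A(B,-)$ through right multiplication on $B$.
\end{lem}

The complex $R$ is the balanced dualizing complex of $B$ \cite{Ye1}. It exists by \cite[Theorem 6.3]{VdB1}, since the condition $\chi$ and finiteness of cohomological dimension hold for $A$ and pass to $B$ \cite[Section 8]{AZ}. Properties (i) and (ii) belong to the definition of a dualizing complex, and (iii) is local duality over $A$ \cite[Theorem 5.1]{VdB1}; see also \cite[Section 4]{YZ}. None of this requires the Auslander condition.

We also use the graded Goldie theorem \cite{GS}. If $B$ is Noetherian and graded prime, then its regular homogeneous elements form an Ore set on both sides, and the ring of fractions $Q$ is graded simple Artinian. Thus every graded $Q$-module is a direct sum of shifts of one graded simple module. A graded left $B$-module $M$ is {\it torsion} if $Q\ot_BM=0$, and similarly on the right.

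Finally we recall minimal models. When a homological degree $|\cdot|$ is present, we call the grading of $A$ the {\it weight}; commutators and derivations follow the Koszul sign rule. A {\it minimal model} of $A$ is a weight-preserving quasi-isomorphism $(T(X),\partial_0)\to A$ of differential graded algebras, where $X=\op_{i\ge0}X_i$ has positive weights and $\partial_0X\subseteq T^{\ge2}(X)$. Minimal models exist, $X_i\cong\Tor^A_{i+1}(\k,\k)$, and the quadratic part of $\partial_0$ is dual, up to signs, to the Yoneda product. If $A$ is AS-Gorenstein of global dimension $d\ge3$, Lemma \ref{known}(i) therefore gives
$$X=V\op\k z,\qquad V=X_0\op\cdots\op X_{d-2},\qquad |z|=d-1.$$
Here $z$ has weight $\ell$, the quadratic part of $\partial_0z$ is a nondegenerate tensor in $V\ot V$, and all weights of $V$ are less than $\ell$.

\section{Noetherian AS-Gorenstein algebras of finite global dimension}

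In this section $A$ is Noetherian and AS-Gorenstein of finite global dimension. A finitely generated graded left or right $A$-module $M$ has a finite free resolution, so $q_M(t)=H_M(t)/H_A(t)$ lies in $\mathbb Z[t,t^{-1}]$. Put
$$\rk M=q_M(1)=\lim_{t\to1^-}H_M(t)/H_A(t).$$
By Lemma \ref{known}(iii) this is a nonnegative integer. It is additive on exact sequences and invariant under shifts.

Let $B$ be a graded prime factor algebra of $A$, with graded ring of fractions $Q$. For a finitely generated graded left or right $B$-module $M$, put
$$e(M)=\lim_{t\to1^-}H_M(t)/H_B(t).$$
The limit exists: the ratio is a rational function, and on $(0,1)$ it lies between $0$ and $\sum_it^{n_i}$, where the $n_i$ are the degrees of generators of $M$. The function $e$ is nonnegative, additive and invariant under shifts, and it depends only on the graded vector space $M$.

\begin{lem}\label{torsion}
{\rm(i)} A finitely generated graded $B$-module $M$ is torsion if and only if $e(M)=0$.

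{\rm(ii)} If $M$ is a graded $B$-bimodule, finitely generated on both sides, then the natural maps
$Q\ot_BM\to Q\ot_BM\ot_BQ\leftarrow M\ot_BQ$ are bijective.
\end{lem}
\proof (i) We consider left modules. A torsion module $M$ is a quotient of a finite sum of shifts of modules $B/Bc$, with $c$ regular and homogeneous. Since $H_{B/Bc}=(1-t^{\deg c})H_B$, we get $e(M)=0$. If $M$ is not torsion, then $Q$ embeds in a finite sum of shifts of $Q\ot_BM$. Clearing the denominator in the image of $1$, we embed $B$ in a finite sum of shifts of $M$. Hence $e(M)>0$.

(ii) The left torsion submodule of $M$ is a subbimodule, finitely generated on both sides. By (i) it is also torsion on the right. By symmetry the left and right torsion submodules coincide. Factoring them out does not change the three terms, so we may assume that $M$ is torsionfree on both sides. Right multiplication by a regular homogeneous element $c$ then gives an injection $Q\ot_BM\to(Q\ot_BM)(\deg c)$. These graded left $Q$-modules have the same finite length, so the injection is bijective. Thus the first map is bijective, and the second is treated in the same way. \qed

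We now localize the dualizing complex, a technique taken from Yekutieli and Zhang \cite[Section 6]{YZ}.

\begin{lem}\label{onedegree} The left $B$-modules $\Ext^i_A(B,A)$ are finitely generated, and at most one of them is not torsion.
\end{lem}
\proof Let $R$ be as in Lemma \ref{dual}. The first claim follows from parts (i) and (iii) of that lemma. Since $Q$ is flat on both sides, Lemma \ref{torsion}(ii) gives quasi-isomorphisms
$$Q\ot_BR\longrightarrow Q\ot_BR\ot_BQ\longleftarrow R\ot_BQ.$$
Consequently
$$\Ext^i_Q(Q\ot_BR,Q\ot_BR)\cong\Ext^i_B(R,R\ot_BQ)\cong\Ext^i_B(R,R)\ot_BQ.$$
For the last isomorphism, replace the first argument by a bounded above complex of finitely generated free left $B$-modules. Thus the left hand side vanishes for $i\ne0$.

A bounded complex of graded $Q$-modules is quasi-isomorphic to its cohomology, and there is a nonzero homogeneous map between any two nonzero graded $Q$-modules. Hence $Q\ot_BH^i(R)\neq0$ for at most one $i$. \qed

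\begin{prop}\label{rankone} Let $\p$ be a graded prime ideal of $A$ which is the left annihilator of a nonzero graded ideal $I$. Then $\rk(A/\p)=1$ and $\rk I>0$.
\end{prop}
\proof Put $B=A/\p$, and let $a_1,\dots,a_n$ be homogeneous generators of $I$ as a right ideal. The map $b\mapsto(ba_1,\dots,ba_n)$ is an embedding of left modules
\begin{equation}\label{embed}
B\hookrightarrow\textstyle\bigoplus_{j=1}^nI(\deg a_j).
\end{equation}
So $I$ is not a torsion left $B$-module. It is a left $B$-submodule of $\Hom_A(B,A)=\{a\in A:\p a=0\}$. By Lemma \ref{onedegree}, $\Ext^i_A(B,A)$ is therefore torsion for all $i>0$.

We claim that, for every finitely generated graded left $A$-module $M$, the left $B$-module $\Ext^i_A(B,M)$ is finitely generated and torsion for all $i>0$. We have just proved this for free modules. In general, take an exact sequence $0\to M'\to F\to M\to0$ with $F$ finitely generated and free. The sequence
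$$\Ext^i_A(B,F)\longrightarrow\Ext^i_A(B,M)\longrightarrow\Ext^{i+1}_A(B,M')$$
of left $B$-modules is exact, so the claim follows by induction on the projective dimension of $M$.

Now apply $\Hom_A(-,B)$ to a finite free resolution of ${}_AB$. This yields
$$\sum_{i\ge0}(-1)^iH_{\Ext^i_A(B,B)}(t)=q_B(t^{-1})H_B(t).$$
Divide by $H_B(t)$ and let $t\to1^-$. The term with $i=0$ contributes $1$, because $\Hom_A(B,B)\cong B$. The other terms contribute $0$, by the claim and Lemma \ref{torsion}(i). Thus $\rk B=q_B(1)=1$, and (\ref{embed}) gives $\rk I>0$. \qed

The proposition rules out nonzero ideals of rank zero. The passage from there to the absence of zero divisors is the multiplicity argument of Artin, Tate and Van den Bergh \cite[Section 3]{ATV}.

\begin{thm}\label{domain} A Noetherian AS-Gorenstein algebra of finite global dimension over any field is a domain.
\end{thm}
\proof Let $N$ be the sum of all graded left ideals of rank zero. It is a finite sum, so $\rk N=0$. For homogeneous $a\in A$, the left ideal $Na$ is a quotient of a shift of $N$, so $Na\subseteq N$. Thus $N$ is an ideal.

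Suppose that $N\ne0$. Among the nonzero graded ideals $I\subseteq N$ choose one whose left annihilator $\p$ is maximal. Then $\p$ is graded prime. Indeed, let $J,J'$ be graded ideals with $JJ'\subseteq\p$ and $J'\not\subseteq\p$. The nonzero ideal $J'I\subseteq I$ is killed by $\p+J$, so $J\subseteq\p$. Proposition \ref{rankone} now gives $\rk I>0$, which contradicts $I\subseteq N$. Hence $N=0$, that is, every nonzero graded left ideal has rank at least $1$.

Let $a\ne0$ be homogeneous, with left annihilator $L$. Then $\rk L+\rk Aa=\rk A=1$ and $\rk Aa\ge1$. So $\rk L=0$ and $L=0$. Considering leading terms, we conclude that $A$ is a domain. \qed

\begin{cor}\label{units} Every deformation $U$ of $A$ is a domain, and its units are the nonzero scalars.
\end{cor}
\proof Since $\gr U$ is a domain, filtration degrees add under multiplication. \qed

\section{Deformations of AS-Gorenstein algebras and potentials}

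In this section $A$ is AS-Gorenstein of global dimension $d\ge3$, not necessarily Noetherian, and $U$ is a deformation of $A$. We write $T=T(X)$, and $F_m$ denotes the part of weight at most $m$. A {\it model} of $U$ is a differential $\partial$ on $T$ together with a morphism of differential graded algebras $\pi:(T,\partial)\to U$, both preserving filtrations, whose associated graded morphism is a minimal model of $A$. We shall use repeatedly that a filtered chain map which is a quasi-isomorphism on $\gr$ is one on each $F_m$.

\begin{lem}\label{model} The algebra $U$ has a model.
\end{lem}
\proof Fix a minimal model $\pi_0:(T,\partial_0)\to A$. Suppose that $\partial$ and $\pi$ have been defined on the generators of weight less than $m$. Then $F_{m-1}T\to F_{m-1}U$ is a surjective quasi-isomorphism, so its kernel $K$ is acyclic. Let $x$ be a basis element of $X$ of weight $m$. If $|x|=0$, let $\pi(x)$ be a lift of $\pi_0(x)$.

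Otherwise put $f=\partial_0x$, which involves only generators of weight less than $m$. There is $f'\in F_{m-1}T$ with $\partial(f-f')=0$ and $\pi(f-f')=0$. If $|x|=1$, this holds because $\pi(f)\in F_{m-1}U$. If $|x|\ge2$, it holds because $\partial f$ is a cycle of $K$. Set $\partial x=f-f'$ and $\pi(x)=0$. \qed

Fix a model. Let $\Omega=\ker(T\ot T\to T)$ and $Da=a\ot1-1\ot a$. Then $\Omega\cong T\ot X\ot T$ is a semifree differential graded bimodule on the elements $Dx$. The cone of $U\ot_T\Omega\ot_TU\to U\ot U$ is a filtered complex
$$P:\quad0\to U\ot\k z\ot U\to U\ot X_{d-2}\ot U\to\cdots\to U\ot X_0\ot U\to U\ot U\to 0.$$
Its associated graded complex is the minimal bimodule resolution of $A$, so $P$ resolves $U$. Write
$$\partial z=\sum_s\tilde a_sy_s\tilde b_s+(\text{words with no letter in }X_{d-2}),$$
where $y_s\in X_{d-2}$ and $\tilde a_s,\tilde b_s\in T(X_0)$. Put $a_s=\pi(\tilde a_s)$ and $b_s=\pi(\tilde b_s)$. Up to sign, the leftmost map of $P$ sends $1\ot z\ot1$ to $\sum_sa_s\ot y_s\ot b_s$.

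The filtration of $\Hom_{U^e}(P,U\ot U)$ is exhaustive and bounded below. By Lemma \ref{known}(ii), this complex has cohomology only in degree $d$, and $E=\Ext^d_{U^e}(U,U\ot U)$ satisfies $\gr E\cong{}_1A_\zeta(\ell)$. Let $\varpi\in E$ be the class of the map $1\ot z\ot1\mapsto1\ot1$. It spans the lowest piece of the filtration, and so it generates $E$ freely on either side. The formula
$$\varpi a=\xi(a)\varpi\qquad(a\in U)$$
defines a filtration-preserving automorphism $\xi$ with $\gr\xi=\zeta$ and $E\cong{}_1U_\xi$; compare \cite{Ye2} and \cite[Lemma 2.1]{HVZ}. Comparison maps between the resolutions attached to two models can be chosen to preserve filtrations. Hence neither $\k\varpi$ nor $\xi$ depends on the model. We call $\xi$ the {\it filtered Nakayama automorphism}. The algebra $U$ is Calabi-Yau if and only if $\xi$ is inner.

By construction, the bimodule $E$ is presented by the generator $\varpi$ and the relations $\sum_s\alpha(y_s)\,b_s\varpi a_s=0$ for $\alpha\in X_{d-2}^*$. It follows that
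\begin{equation}\label{xi}
\sum_sb_s\xi(a_s)\ot y_s=0\quad\text{in }U\ot X_{d-2}.
\end{equation}
Conversely, if $\sum_sb_sa_s\ot y_s=0$, then $\varpi\mapsto1$ defines a bimodule map $E\to U$, which forces $\xi=\id$.

Suppose that $A$ is generated in degree one. By nondegeneracy $X_{d-2}$ has weight $\ell-1$. For bases $x_1,\dots,x_n$ of $X_0$ and $y_1,\dots,y_n$ of $X_{d-2}$, the terms of $\partial z$ involving $X_{d-2}$ are then
$$\sum_{i,j}(m_{ji}\,x_iy_j+m'_{ji}\,y_jx_i)+\sum_j\lambda_jy_j,$$
where the scalar matrices $M=(m_{ji})$ and $M'=(m'_{ji})$ are invertible. Substituting in (\ref{xi}), we arrive at the following extension of \cite[Propositions 2.2 and 4.8]{HVZ}.

\begin{prop}\label{nak} We have $\xi=\id$ if and only if $\sum_sb_sa_s\ot y_s=0$. If $A$ is generated in degree one, then
$$\xi(\mathbf x)=-M^{-1}(M'\mathbf x+\lambda),$$
where $\mathbf x$ and $\lambda$ are the columns with entries $\pi(x_i)$ and $\lambda_j$.
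\end{prop}

We turn to potentials. Let $\tau$ be the signed rotation of nonempty words, $\tau(ax)=(-1)^{|a||x|}xa$ for a letter $x$. A {\it potential} is an element $w\in T^{\ge1}(V)$ with $\tau w=w$.

Let $\eta\in V\ot V$ be nondegenerate, of homological degree $d-2$ and weight $\ell$, with $\tau\eta=-\eta$. Write $\eta=\sum_iv_iv^i$, where $\{v_i\}$ and $\{v^i\}$ are homogeneous bases of $V$. Each $h\in T^{\ge1}(V)$ of a given homological degree determines a unique derivation $\theta_h$ of $T(V)$ such that $h=\sum_i\theta_h(v_i)v^i$, and every homogeneous derivation arises in this way. Using $\eta=-\tau\eta$ when $\theta_h$ acts on the second factor, we find
\begin{equation}\label{ham}
\theta_h(\eta)=h-\tau h.
\end{equation}
We say that $U$ is {\it defined by a potential} if it has a model with
$$\partial z=\eta,\qquad\partial|_V=\theta_w,$$
for some $\eta$ as above and some potential $w$ of homological degree $d-3$ and weight at most $\ell$. These models are the differential graded algebras of \cite[Section 3.6]{Gi} and \cite{VdB2}, with terms of lower weight allowed. For $d=3$ we have $w\in T(X_0)$, and $\partial X_1$ is the span of the partial derivatives of $w$. So in this case $U$ is the quotient of $T(X_0)$ by these derivatives, as in \cite{BT,HVZ}.

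The next proof adapts to filtered algebras the method of Van den Bergh \cite{VdB2}, in which a lifting to cyclic homology is followed by a Darboux argument.

\begin{prop}\label{pot} The deformation $U$ is defined by a potential if and only if $\xi=\id$.
\end{prop}
\proof If $\partial z=\eta$ and $\tau\eta=-\eta$, then the terms of $\partial z$ involving $X_{d-2}$ have the form $\sum_j(x_jy_j-y_jx_j)$ with $x_j\in X_0$. So $\xi=\id$ by Proposition \ref{nak}. Conversely, assume that $\xi=\id$. We change a given model in two steps.

{\it Step 1: we may assume that $\partial z\in[T(V),T(V)]$.} Put $T_\natural=T/(\k+[T,T])$ and $\Omega_\natural=\Omega/[T,\Omega]\cong T\ot X$. Consider the sequence of filtered complexes
\begin{equation}\label{cyc}
0\longrightarrow T_\natural\overset{D}\longrightarrow\Omega_\natural\overset{\beta}\longrightarrow[T,T]\longrightarrow0,\qquad\beta(a\,Db)=[a,b].
\end{equation}
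Identify $\Omega_\natural$ with $T^{\ge1}(X)$ by $a\,Dx\mapsto ax$. On words of length $n$ we then have $D=1+\tau+\cdots+\tau^{n-1}$ and $\beta=1-\tau$. As the characteristic is zero, (\ref{cyc}) is exact on each $F_m$.

Since $\Omega$ is semifree, the map $\Omega_\natural\to\Omega\ot_{T^e}U=U\ot X$ is a quasi-isomorphism on $\gr$. In particular $H_d(\gr\Omega_\natural)=0$, because $X_d=0$. Contraction with the weight derivation gives a chain map $\gr\Omega_\natural\to\gr T_\natural$, whose composite with $D$ is multiplication by the weight. All weights of $T_\natural$ are positive, so $H_d(\gr T_\natural)=0$. Also $H_{d-1}(\gr T/\k)=0$. The sequence $0\to[T,T]\to T/\k\to T_\natural\to0$ now gives $H_{d-1}(\gr[T,T])=0$, and hence $H_{d-1}(F_\ell[T,T])=0$. By (\ref{cyc}), the map
\begin{equation}\label{onto}
H_{d-1}(F_\ell T_\natural)\longrightarrow H_{d-1}(F_\ell\Omega_\natural)\cong H_{d-1}(F_\ell(U\ot X))
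\end{equation}
is surjective.

The differential of $1\ot z\in U\ot X$ is $\sum_sb_sa_s\ot y_s$, which vanishes by Proposition \ref{nak}. So the target of (\ref{onto}) is $\k(1\ot z)$. Now $F_\ell T=\k z\op F_\ell T(V)$, and the elements of $T(V)$ of homological degree $d-1$ map to zero in $U\ot X$. Thus there is $f\in F_\ell T(V)$ with $|f|=d-1$ such that $z+f$ is a cycle of $T_\natural$. Taking $z+f$ as the new generator $z$, we obtain a model with $\partial z\in\k+[T,T]$. Since $|\partial z|=d-2>0$, in fact $\partial z\in[T(V),T(V)]$.

{\it Step 2: we may assume that $\partial z=\eta$.} Let $\eta$ be the component of $\partial z$ of weight $\ell$ and length 2. It is nondegenerate, and $\tau\eta=-\eta$ by Step 1. Define the {\it size} of a word to be twice its weight minus its length. This is a grading of $T(V)$ in which all letters have positive size. The size of $\eta$ is $2\ell-2$. Every word in $\gamma=\partial z-\eta$ has length at least 2 and weight at most $\ell$, with at least one inequality strict, and so has smaller size.

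Suppose that $\gamma\ne0$, and let $\gamma_0$ be its component of largest size $\sigma$. As $\gamma_0$ is a sum of commutators, $\gamma_0=h-\tau h$ for some $h$ of size $\sigma$, homological degree $d-2$ and weight at most $\ell$. The derivation $\theta_h$ preserves homological degree, does not raise weight, and lowers size by $2\ell-2-\sigma>0$. Let $\phi$ be the algebra endomorphism of $T$ with $\phi(z)=z$ and $\phi(v)=v-\theta_h(v)$ for $v\in V$. Then $1-\phi$ is locally nilpotent, so $\phi$ is an automorphism, and both $\phi$ and $\phi^{-1}$ preserve the weight filtration. Hence $(\phi\partial\phi^{-1},\pi\phi^{-1})$ is again a model. By (\ref{ham}), its differential sends $z$ to
$$\phi(\eta+\gamma)=\eta-\theta_h(\eta)+\gamma_0+\gamma'=\eta+\gamma',$$
where $\gamma'\in F_\ell[T(V),T(V)]$ involves only sizes less than $\sigma$. After finitely many such changes we reach $\partial z=\eta$.

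Finally, $\partial$ preserves $T(V)$. So $\partial|_V=\theta_w$ for some $w$ of homological degree $d-3$ and weight at most $\ell$. By (\ref{ham}), $w-\tau w=\partial\eta=\partial^2z=0$, and $w$ is a potential. \qed

Together with Section 2 this gives our main result on deformations.

\begin{thm}\label{main} Let $A$ be an AS-Gorenstein algebra of global dimension $d\ge3$, and let $U$ be a deformation of $A$. Assume one of the following:

{\rm(a)} $A$ is Noetherian;

{\rm(b)} $A$ is a domain;

{\rm(c)} $A$ is Calabi-Yau and generated in degree one, and $1\notin[U,U]$.

\noindent Then the following are equivalent:

{\rm(i)} $U$ is Calabi-Yau;

{\rm(ii)} the filtered Nakayama automorphism of $U$ is the identity;

{\rm(iii)} $U$ is defined by a potential.

\noindent If they hold, then $A$ is Calabi-Yau.
\end{thm}
\proof Conditions (ii) and (iii) are equivalent by Proposition \ref{pot}. They imply (i), and they imply $\zeta=\gr\xi=\id$. Assume (i), so that $\xi$ is conjugation by a unit $u$. In case (a), $u$ is a scalar by Corollary \ref{units}, and the proof of that corollary covers case (b).

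In case (c), $\gr\xi=\id$. So for $x\in F_1U$ the element $\xi(x)-x=[u,xu^{-1}]$ lies in $\k\cap[U,U]=0$. Since $F_1U$ generates $U$, we get $\xi=\id$. \qed

\begin{rem} Taking traces shows that $1\notin[U,U]$ whenever $U$ has a nonzero finite dimensional module. Thus case (c) includes the augmented deformations considered in \cite{HVZ}.
\end{rem}

\section{Deformations of Calabi-Yau algebras of dimension 3}

Outside the Noetherian case zero divisors do occur, as Example \ref{example} will show. In dimension 3, however, a nontrivial Nakayama automorphism supplies a derivation which excludes the ones that matter.

\begin{lem}\label{regular} Let $A$ be AS-Gorenstein of global dimension 3. Let $\delta$ be a derivation of $A$ of degree $-1$ with $\delta(x)=1$ for some $x\in A_1$. Then every nonzero central homogeneous element $g$ with $\delta(g)=0$ is regular.
\end{lem}
\proof The derivation $\delta$ induces a locally nilpotent derivation of $C=A/gA$. Given $0\ne c\in C$, choose $n\ge0$ with $\delta^n(c)\ne0=\delta^{n+1}(c)$. Then $\delta^{n+1}(xc)=(n+1)\delta^n(c)\ne0$, so $xc\ne0$. Thus $\Hom_A(\k,C)=0$.

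By the AS-Gorenstein condition, the dual of the minimal resolution of ${}_A\k$ is a resolution of $\k_A(\ell)$. Hence $\Tor^A_3(\k,C)\cong\Hom_A(\k,C)(-\ell)=0$, and ${}_AC$ has projective dimension at most 2. The annihilator $I$ of $g$ fits into an exact sequence
$$0\longrightarrow I(-\deg g)\longrightarrow A(-\deg g)\overset{g}\longrightarrow A\longrightarrow C\longrightarrow0.$$
So $I$ is a bounded below graded projective left module, and is therefore free. Since $gI=0$ and $g\ne0$, we get $I=0$. \qed

\begin{prop}\label{inner} Let $A$ be AS-Gorenstein of global dimension 3 and generated in degree one, and let $U$ be a deformation of $A$. If $\phi$ is a filtration-preserving inner automorphism of $U$ with $\gr\phi=\id$, then $\phi=\id$.
\end{prop}
\proof The map $\phi-\id$ lowers the filtration by one, and it induces a derivation $\delta$ of $A$ of degree $-1$. Suppose that $\phi\ne\id$. Since $F_1U$ generates $U$, we have $\delta(x)=1$ for some $x\in A_1$.

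Let $\phi$ be conjugation by $u$. Then $u$ is not a scalar, so its leading form $g\in A$ has positive degree. The identity $ua=\phi(a)u$ shows that $g$ is central, and $\phi(u)=u$ shows that $\delta(g)=0$. By Lemma \ref{regular}, $g$ is regular. But $uu^{-1}=1$ implies that $g$ annihilates the leading form of $u^{-1}$, a contradiction. \qed

\begin{thm}\label{three} Let $A$ be a graded Calabi-Yau algebra of dimension 3 generated in degree one, and let $U$ be any deformation of $A$. Then $U$ is Calabi-Yau if and only if it is defined by a potential.
\end{thm}
\proof The algebra $A$ is AS-Gorenstein of global dimension 3 \cite[Lemma 1.2]{RRZ}, and $\gr\xi=\zeta=\id$. By Proposition \ref{inner}, $\xi$ is inner if and only if $\xi=\id$. Now apply Proposition \ref{pot}. \qed

The ``if'' part of the theorem is due to Berger and Taillefer \cite[Theorem 3.6]{BT}. We also obtain two cases in which the domain hypothesis of \cite[Theorem 2.7]{HVZ} can be omitted.

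\begin{cor} Let $A=T(A_1)/(S)$ be a Koszul Calabi-Yau algebra which is Noetherian or has dimension 3. Let $\nu:S\to A_1$ and $\theta:S\to\k$ be linear maps such that
$$U=T(A_1)/(r-\nu(r)-\theta(r):r\in S)\quad\text{and}\quad U'=T(A_1)/(r-\nu(r):r\in S)$$
are deformations of $A$. Then $U$ is Calabi-Yau if and only if $U'$ is.
\end{cor}
\proof By \cite[Propositions 2.2 and 2.4]{HVZ}, the two algebras have Nakayama automorphisms given on generators by the same formula $x_i\mapsto x_i+c_i$, with $c_i\in\k$. By Corollary \ref{units} or Proposition \ref{inner}, each of them is inner exactly when all $c_i$ vanish. \qed

\begin{exa}\label{example} Take eight generators of degree one, ordered as
$$a>x>t_1>t_2>t_3>t_4>b>y,$$
and let $w$ be the sum of the three rotations of
$t_1[a,b]+t_2[a,y]+t_3[x,b]+t_4xy$. Then $w=\sum_vr_vv=\sum_vvr_v$, where $v$ runs over the generators and
\begin{align*}
r_{t_1}&=[a,b],& r_a&=[b,t_1]+[y,t_2],\\
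r_{t_2}&=[a,y],& r_b&=[t_1,a]+[t_3,x],\\
r_{t_3}&=[x,b],& r_x&=[b,t_3]+yt_4,\\
r_{t_4}&=xy,& r_y&=[t_2,a]+t_4x.
\end{align*}
Let $A$ be the algebra with relations $r_v$. For $c\in\k$, let $U_c$ be the algebra with relations $p_a=r_a+cb$, $p_{t_2}=r_{t_2}-1$, and $p_v=r_v$ for the other generators $v$. We have
\begin{equation}\label{syz}
\sum_v[v,r_v]=0,\qquad\sum_v[v,p_v]=c\,p_{t_1}.
\end{equation}
In the degree-lexicographic order, both sets of relations have the leading words
$$ab,\quad ay,\quad xb,\quad xy,\quad t_1b,\quad at_1,\quad t_3b,\quad at_2.$$
The only overlap is $at_1b$. It is the leading word of $ap_a$ and of $p_bb$. All other products $vp_v$ and $p_vv$ have smaller leading words, and the same holds for the $r_v$. So (\ref{syz}) resolves the overlap. By the diamond lemma \cite{Be}, both sets of relations are Gr\"obner bases.

It follows that $U_c$ is a deformation of $A$, and that $A$ is Koszul, its quadratic dual having Hilbert series $1+8t+8t^2+t^3$. The products into the top degree of the dual are given by $w$. They are nondegenerate because the $r_v$ are linearly independent, and symmetric because $\tau w=w$. Hence $A$ is Calabi-Yau of dimension 3 \cite[Lemma 1.1 and Corollary 4.3]{HVZ}.

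The algebra $A$ is not a domain, since $xy=0$. In particular the Noetherian hypothesis cannot simply be deleted from Theorem \ref{domain}. No $U_c$ has an augmentation, since $[a,y]=1$ in $U_c$. Thus neither \cite[Theorem 4.11]{HVZ} nor Theorem \ref{main} applies.

By (\ref{syz}), $U_c$ has a model in which $X_1$ has a basis $\{e_v\}$, with $\partial e_v=p_v$ and $\partial z=\sum_v[v,e_v]-c\,e_{t_1}$. Proposition \ref{nak} gives $\xi(t_1)=t_1+c$, the other generators being fixed. By Proposition \ref{inner}, $U_c$ is Calabi-Yau if and only if $c=0$. In that case it is defined by the potential $w-t_2$.
\end{exa}

\begin{rem} We do not know whether Theorem \ref{main} holds with none of the conditions (a)--(c). If $A$ is Calabi-Yau and generated in degree one, a counterexample would require $d\ge4$, a non-Noetherian algebra $A$ with zero divisors, and $1\in[U,U]$. Nor does Theorem \ref{domain} decide whether AS-regular algebras of finite Gelfand-Kirillov dimension are Noetherian.
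\end{rem}

\end{document}
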